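\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ag}{\widehat{\mathfrak g}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\al}{\alpha}
\newcommand{\tr}{\widetilde\rho}
\newcommand{\bW}{\overline W}
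\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{\bf Minimal models of superconformal W-algebras\\ at boundary admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantum reduction at boundary admissible levels is studied for all simple Lie
superalgebras with non-degenerate Killing form. The simple affine vertex algebra is
shown to have a nilpotent associated variety and a semisimple category $\mathcal O$.
The simple W-algebra attached to an open orbit of this variety is proved to be
$C_2$-cofinite and rational in the Neveu--Schwarz sector, in the Ramond sector, and in
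every inner twisted sector of finite order. For principal W-algebras the irreducible
modules are classified. This gives infinite series of minimal models for $sl(m|n)$,
$osp(m|2n)$, $G(3)$ and $F(4)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Quantum hamiltonian reduction attaches a vertex algebra $W^k(\fg,f)$ to a Lie
superalgebra $\fg$, an even nilpotent element $f$ and a level $k$ \cite{KRW,KW1}. The
familiar superconformal algebras are of this form. The twisted version of the
construction, which gives the Ramond sector, was developed by Kac and Wakimoto
\cite{KW2} and by Noyvert \cite{N}. A main purpose of the theory is to find the
\emph{minimal models}. These are the cases in which the simple quotient $W_k(\fg,f)$ is
lisse ($C_2$-cofinite) and rational (all positive energy modules are completely
reducible).

For a Lie algebra $\fg$ the expected minimal models were described by Frenkel, Kac and
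Wakimoto \cite{FKW} and by Kac and Wakimoto \cite{KW3}. Arakawa proved that they are
lisse \cite{A1}, and rational when $f$ is principal \cite{A2}. His proof rests on the
semisimplicity of the category $\mathcal O$ of an admissible affine vertex algebra
\cite{A3}. Rationality for the other nilpotent elements is due to Arakawa and van Ekeren
\cite{AE} and McRae \cite{McR}.

For superalgebras rationality has been obtained one family at a time. The $N=1$ and $N=2$
algebras were treated by Adamovi\'c \cite{Ad}. Coset constructions and dualities give
series of minimal models for $sl(n|1)$ and $osp(2|2n)$ \cite{CGN}, for $osp(1|2n)$
\cite{CL}, and recently for $sl(n+1|n)$ \cite{CKLSS}. The theorem of \cite{A3} extends to
$osp(1|2n)$ \cite{GS}. In the presence of isotropic roots, however, an admissible affine
vertex algebra may have infinitely many irreducible highest weight modules. The boundary
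admissible levels
\[
k+h^\vee=h^\vee/u
\]
are expected to behave better. Their characters are given by product formulas
\cite{GK,KW4}, and Li and Wang conjectured that the category $\mathcal O$ is semisimple
at these levels (see the introduction of \cite{LW}).

In the present paper we treat these levels uniformly for all $\fg$ with $h^\vee\ne0$. We
prove the following.
\begin{enumerate}
\item The associated variety of the simple affine vertex algebra $L_k(\fg)$ consists of
nilpotent elements. Its category $\mathcal O$ is semisimple and has
$u^{\text{rank}\,\fg}$ simple objects. Their highest weights are given by the twisted Weyl
vectors of \cite{N} (Theorem~\ref{t:affine}).
\item If $f$ lies in an open orbit of this variety, then $W_k(\fg,f)$ is lisse, and it is
rational in every inner twisted sector of finite order (Theorem~\ref{t:main}).
\item If $f$ is principal, the irreducible modules of a sector correspond to the regular
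conjugacy classes of $u$-th roots of one element of the even group
(Theorem~\ref{t:principal}).
\end{enumerate}

The proof starts from a copy of the adjoint module formed by singular vectors of dimension
$u$ in the vacuum module. Its zero modes impose $r=\text{rank}\,\fg$ equations of degree
$u$ on the highest weight. Varying the twisting, we find a difference equation for them.
It shows that they have no solutions at infinity, and it produces $u^r$ distinct
solutions. By B\'ezout's theorem there are no others, and all of them are simple. This
gives (1). The passage to W-algebras follows the plan of \cite{A2,AE} and uses Losev's
results on Harish-Chandra bimodules \cite{Lo}.

Section~\ref{s:levels} fixes the levels and describes the twisted Weyl vector. The affine
vertex algebra is studied in Section~\ref{s:affine}, the twisted reduction in
Section~\ref{s:red}, and the algebra of zero modes in Section~\ref{s:zero}.
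Section~\ref{s:main} contains the statement and the derivation of the main results.
Examples are given in Section~\ref{s:ex}, and Section~\ref{s:disc} compares the method
with earlier work. Two standard facts are proved in the Appendix in the generality that we
need.

All algebras, ideals and modules are $\ZZ/2$-graded and defined over $\CC$. Irreducible
modules are counted up to a change of parity.

\section{Boundary levels of a Lie superalgebra}\label{s:levels}

Let $\fg$ be a simple finite dimensional Lie superalgebra with non-degenerate Killing
form. Thus $\fg$ is a simple Lie algebra, $sl(m|n)$ with $m\ne n$, $osp(m|2n)$ with
$m\ne 2n+2$, $G(3)$ or $F(4)$. We use the form $(a|b)=\half\str(\ad a\ad b)$, so that
$h^\vee=1$, and identify a Cartan subalgebra $\fh$ with $\fh^*$. Put $s_\al=1$ for an even
root and $s_\al=-1$ for an odd root. Then
\begin{equation}\label{e:kill}
\sum_{\al\in\Delta_+}s_\al\,\al(y)\,\al=y,\qquad y\in\fh .
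\end{equation}
Let $Q$ be the root lattice, of rank $r=\dim\fh$, let $\fh_\RR$ be its real span, and let
$Q^*=\{\omega\in\fh\mid(\omega|Q)\subset\ZZ\}$. By \eqref{e:kill}, $Q^*\subset Q$. Let
$G\subset\text{Aut}\,\fg$ be the connected group with Lie algebra $\fg_{\bar0}$. The map
$y\mapsto e^{2\pi i\ad y}$ identifies $\fh/Q^*$ with a maximal torus of $G$. This torus
contains the parity automorphism.

Let $D$ be the least positive integer with $D(\nu|\nu)\in2\ZZ$ for all $\nu\in Q$. Then
$(Q|Q)$ and $(\rho|Q)$ lie in $\frac1D\ZZ$. A \emph{boundary admissible level} is
\begin{equation}\label{e:level}
k=-1+1/u,\qquad u\in\ZZ,\quad u\ge2,\quad \gcd(u,D)=1 .
\end{equation}
The condition on $u$ is made explicit in Section~\ref{s:ex}. It forces $u$ to be odd if
twice a root is a root. It also gives
\begin{equation}\label{e:coprime}
Q\cap\tfrac1uQ^*=Q^* .
\end{equation}
We assume \eqref{e:level} from now on.

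View an affine root $\al+n\delta$ as the function $\al(y)+n$ on $\fh_\RR$. The zero sets of
the real roots cut $\fh_\RR$ into \emph{chambers}, and each chamber $C$ defines a set of
positive affine roots. The usual one belongs to the chamber $C_0$ on which $0<\al<1$ for
all $\al\in\Delta_+$.

Let $C$ and $C'$ be adjacent chambers. The roots which vanish on their common wall are
either $\pm\beta$, or $\pm\beta,\pm2\beta$ with $\beta$ odd. Choose $\beta=\al+n\delta$
positive on $C$. Put $\eta=-1$ if $(\al|\al)=0$, and $\eta=1$ otherwise. This notation is
used whenever a wall is crossed.

For $y\in C$ define
\begin{equation}\label{e:rho}
\tr(y)=\sum_{\al\in\Delta_+}s_\al\big(\half-\{\al(y)\}\big)\al,\qquad \rho_C=y+\tr(y),
\end{equation}
where $\{\cdot\}$ is the fractional part. The vector $\tr(y)$ is the twisted Weyl vector of
\cite{N} for the twisting $\epsilon_\al=\{\al(y)\}$. It does not depend on $\Delta_+$, and
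it is $Q^*$-periodic. By \eqref{e:kill}, $\rho_C$ depends only on $C$, and
$\rho_{C_0}=\rho$.

\begin{lemma}\label{l:rho}
{\rm(a)} $\rho_{C'}=\rho_C-\eta\al$, and $\rho_{C+\omega}=\rho_C+\omega$ for
$\omega\in Q^*$. In particular $\rho_C\in\rho+Q$.

{\rm(b)} $(\rho_C|\al)+n=\half(\al|\al)$.

{\rm(c)} The function $(\tr(y)|\tr(y))$ extends continuously to $\fh_\RR$. It is invariant
under $Q^*$ and under the Weyl group of $\fg_{\bar0}$.
\end{lemma}

\begin{proof}
Let $y$ be a generic point of the wall. The limits of $\tr$ at $y$ from $C$ and $C'$ are
$\rho'\pm\half\eta\al$, where $\rho'$ is the contribution of the roots with
$\gamma(y)\notin\ZZ$. Each eigenspace of $e^{2\pi i\ad y}$ in $\fg$ is stable under the
root vectors $e_{\pm\al}$, so their bracket has zero supertrace on it. Hence
$(\rho'|\al)=0$. All the statements follow from this and from \eqref{e:rho}.
\end{proof}

Part (b) is the conjecture of Section~3.1 of \cite{N}; compare \cite{KW2}.

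\section{Affine vertex algebra}\label{s:affine}

Let $V^k$ be the universal affine vertex algebra of $\fg$ and $L_k(\fg)$ its simple
quotient. For a vertex algebra $V$ let $R(V)=V/V_{(-2)}V$. The reduced spectrum of $R(V)$
is the \emph{associated variety}, and $V$ is \emph{lisse} if $\dim R(V)<\infty$. One has
$R(V^k)=S(\fg)$.

\subsection{Singular vectors}

The following fact agrees with the product formula for the vacuum character
\cite{GK,KW4}. We derive it from the determinant formula.

\begin{proposition}\label{p:sing}
There is a nonzero even $\fg$-homomorphism $\Phi$ from $\fg$ to the subspace of conformal
dimension $u$ in $V^k$ such that $b_n\Phi(a)=0$ for all $a,b\in\fg$ and $n>0$.
\end{proposition}

\begin{proof}
Let $U^\pm_n$ be the part of degree $\pm n$ in $U(t^{\pm1}\fg[t^{\pm1}])$. Let $E$ be a
$\fg$-module in the category $\mathcal O$, and induce it to $\ag$ at a variable level $k'$.
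The action of $U_n^+$ gives a map
\[
S_n(E):U^-_n\otimes E\to(U_n^+)^*\otimes E,
\]
natural in $E$. Its determinant on the subspace of weight $\mu$ is a polynomial in $k'$,
whose leading coefficient comes from the central terms and is a nonzero constant. Let
$o_{n,\mu}(E)$ be its order of vanishing at $k'=k$. This number is additive in exact
sequences.

For a Verma module $E=M(\nu)$, the Shapovalov matrix of $\ag$ is the product of $S_n(E)$
and Shapovalov matrices of $\fg$. So $\det S_n(E)$ consists of those factors
\[
(\nu+\rho|\al)+m(k'+1)-\tfrac N2(\al|\al),\qquad \al\in\Delta\cup\{0\},
\]
of the affine determinant formula (see \cite{KW1}, or Section~3.1 of \cite{N}) which have
$m\ge1$. Such a factor occurs only if $Nm\le n$. For $\nu\in Q$ it can vanish at $k'=k$
only if $u$ divides $m$. Therefore $o_{n,\mu}(M(\nu))=0$ for $n<u$, and
\[
o_{u,\mu}(M(\nu))=\sum_{\al\in\Delta:\ (\nu+\rho|\al)+1=\frac12(\al|\al)}\dim M(\nu-\al)_\mu .
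\]
The right-hand side does not depend on $u$, and the computation is valid for $u=1$ as well.

Expand the character of the trivial module in the characters of the $M(\nu)$, $\nu\in Q$.
For fixed $n$ and $\mu$ only finitely many terms contribute. We find that
$o_{n,\mu}(\CC)=0$ for $n<u$, and that $o_{u,\mu}(\CC)$ has the same value as for $u=1$,
$k=0$. There $S_1(\CC)$ is $k'$ times the invariant form, so this value is the multiplicity
of the weight $\mu$ in $\fg$.

Thus the maximal submodule of $V^k$ vanishes in dimensions less than $u$. In dimension $u$
the characters of the terms of the Jantzen filtration add up to the character of the simple
module $\fg$. So the maximal submodule is isomorphic to $\fg$ in this dimension; the parity
is determined by the weights.
\end{proof}

Let $I\subset V^k$ be the ideal generated by $\Phi(\fg)$. The modes of the fields
$\sum_n\Phi(a)_nz^{-n-u}$ satisfy
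\begin{equation}\label{e:prim}
[b_m,\Phi(a)_n]=\Phi([b,a])_{m+n}.
\end{equation}

\subsection{Zero modes}\label{s:zm}

Fix $y\in\fh_\RR$. For $a\in\fg$ of weight $\al$, give $a_n$ and $\Phi(a)_n$ the degree
$n+\al(y)$. The map $a\mapsto a_{-\al(y)}-k(y|a)$ identifies
\[
\fg^y=\fh\oplus\bigoplus_{\al(y)\in\ZZ}\CC e_\al
\]
with the degree zero part of $\ag$ at level $k$. For a $\fg^y$-module $X$ let $\Ind X$ and
$\Coind X$ be the induced and the graded coinduced $\ag$-modules. They are graded by a
non-negative \emph{depth}, which a mode of degree $n$ lowers by $n$. Their \emph{top}, the
part of depth zero, is $X$. Let $L(X)$ be the image of $\Ind X\to\Coind X$.

The degree zero modes of $\Phi$ act on the top by elements $\varphi(a)\in U(\fg^y)$,
$a\in\fg^y$. By \eqref{e:prim} the map $\varphi$ is $\fg^y$-equivariant. Put
\begin{equation}
A_y=U(\fg^y)/(\varphi(\fg^y)).
\end{equation}
Again by \eqref{e:prim}, the images of all the $\Phi(a)_n$ span a submodule of $\Ind X$
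with top $\varphi(\fg^y)X$. Hence $I$ acts by zero on $L(X)$ if and only if $X$ is an
$A_y$-module.

Let $v$ be a highest weight vector for a chamber $C$, on which the zero modes of $\fh$ act
by a weight $\lambda$. Define a polynomial map $P_C:\fh\to\fh$ by
\[
\Phi(a)_0\,v=\big(a\,\big|\,P_C(\lambda+\rho_C)\big)v,\qquad a\in\fh .
\]

\begin{lemma}\label{l:wall}
For $\omega\in Q^*$,
\begin{equation}\label{e:flow}
P_{C+\omega}(\Lambda+\omega/u)=P_C(\Lambda).
\end{equation}
For adjacent chambers put $\ell=(\Lambda|\al)+n/u-\half(\al|\al)$. Then
\begin{align}
P_{C'}(\Lambda)&=P_C(\Lambda)+\eta\,\ell^{-1}\big(\al|P_C(\Lambda)\big)\al
&&\text{if }\ell\ne0,\label{e:wall}\\
P_{C'}(\Lambda-\eta\al)&=P_C(\Lambda)&&\text{if }\ell=0.\label{e:wall0}
\end{align}
\end{lemma}

\begin{proof}
The spectral flow $a_n\mapsto a_{n+\al(\omega)}+k(\omega|a)\delta_{n,0}$ turns $v$ into a
highest weight vector of weight $\lambda+k\omega$ for $C+\omega$. It multiplies the field
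of a vector of weight $\al$ killed by all $\omega_n$, $n>0$, by $z^{\al(\omega)}$
\cite{Li}. So it fixes $\Phi(a)_0$ for $a\in\fh$. This gives \eqref{e:flow}.

Now take $y$ generic on the wall. As a vector of a $\fg^y$-module, $v$ has the weight
$\mu=\lambda-ky$, and $(\mu|\al)=\ell$ by Lemma~\ref{l:rho}(b). If $\ell=0$, then $\mu$
defines a one dimensional $\fg^y$-module. It is a highest weight module for both chambers,
which gives \eqref{e:wall0}.

Let $\ell\ne0$ and $(\al|\al)=0$. Normalize $[e_\al,e_{-\al}]=\al$. The vector
$e_{-\al}v$ is a highest weight vector for $C'$ with the same $\Lambda$. We have
$\varphi(e_{-\al})v=c\,e_{-\al}v$, and applying $e_\al$ gives
$c\,\ell=(\al|P_C(\Lambda))$. For $a\in\fh$,
\[
\varphi(a)e_{-\al}v=e_{-\al}\varphi(a)v-\al(a)\varphi(e_{-\al})v ,
\]
and this is \eqref{e:wall}.

Let $(\al|\al)\ne0$. Then $\fg^y=\fs\oplus\al^\perp$ with $\fs=sl(2)$ or $osp(1|2)$. By the
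separation of variables in $U(\fs)$ \cite{Mu}, every even $\fs$-homomorphism
$\fs\to U(\fs)$ is the multiplication by a central element. So $\varphi(a)=ca$ on $\fs$,
with $c$ central in $U(\fg^y)$, and $\varphi(a)$ is central for $a\in\al^\perp$. The module
with highest weight $\mu$ and the module with lowest weight $\mu+\al$ have the same central
character. Hence $P_{C'}(\Lambda)-P_C(\Lambda)=c\al$ and $(\al|P_C(\Lambda))=c\,\ell$.
\end{proof}

\subsection{The leading term}

The image of $\Phi(a)$ in $S(\fg)$ restricts to a function $(a|p(\cdot))$ on
$\fg_{\bar0}$. Here $p:\fg_{\bar0}\to\fg_{\bar0}$ is $G$-equivariant and homogeneous of
degree $u$. The associated variety of $V^k/I$ is
\begin{equation}
\cN_u=\{a\in\fg_{\bar0}\mid p(a)=0\}.
\end{equation}
The polynomial $P_{C_0}$ has degree at most $u$, and its part of degree $u$ is $p|_\fh$.

\begin{proposition}\label{p:lead}
The map $p|_\fh$ is nonzero, it is the leading term of every $P_C$, and it satisfies
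\begin{equation}\label{e:ode}
\partial_\omega p(\Lambda)=u\sum_{\al\in\Delta_+}s_\al
\frac{(\al|\omega)\,(\al|p(\Lambda))}{(\al|\Lambda)}\,\al,\qquad \omega\in\fh .
\end{equation}
A nonzero polynomial solution of \eqref{e:ode} vanishes only at the origin.
\end{proposition}

\begin{proof}
If $P_{C_0}=0$, then $I$ acts by zero on all irreducible highest weight modules. These
include the generic Verma modules. So $I$ acts by zero on all Verma modules and on $V^k$,
which is false. Let $q\ne0$ be the leading homogeneous term of $P_{C_0}$. By
\eqref{e:wall} it is the leading term of every $P_C$.

Take $\omega\in Q^*$ and go from $C+\omega$ to $C$ along a generic segment parallel to
$\omega$. Lemma~\ref{l:wall} expresses $P_C(\Lambda+\omega/u)$ as a product of operators
$1+\eta\,\ell^{-1}\al\otimes\al$ applied to $P_C(\Lambda)$. Each root $\gamma$ with
$\gamma(\omega)>0$ is the finite part of $\gamma(\omega)$ affine roots which change sign on
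the segment. For large $\Lambda$ the first order term of the operator of a wall is the sum
of $s_\gamma\,\gamma\otimes\gamma/(\gamma|\Lambda)$ over those among them which vanish on
this wall. Comparing terms of degree $\deg q-1$, we get \eqref{e:ode} for $q$. It holds for
all $\omega\in\fh$ by linearity. Putting $\omega=\Lambda$ and using \eqref{e:kill}, we see
that every solution is homogeneous of degree $u$. So $q=p|_\fh$.

Let $q$ be any nonzero polynomial solution, and suppose that $q(\Lambda_0)=0$ with
$\Lambda_0\ne0$. Let $q_m$ be the lowest homogeneous term of $q(\Lambda_0+\Lambda)$ as a
polynomial in $\Lambda$, so that $1\le m\le u$. Apply \eqref{e:ode} at the point
$\Lambda_0+\Lambda$ with $\omega=\Lambda$. The terms of degree $m$ give
\[
m\,q_m=u\,Bq_m,\qquad B=\sum_{\al\in\Delta_+,\ (\al|\Lambda_0)=0}s_\al\,\al\otimes\al .
\]
The operator $DB$ preserves $Q$. So its rational eigenvalue $Dm/u$ is an integer, and
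$m=u$. This means that $\partial_{\Lambda_0}q=0$.

Let $Y=\{\omega\mid\partial_\omega q=0\}\ne0$. By \eqref{e:ode} the form
$(\omega'|\partial_\omega q)$ is symmetric. Since the right-hand side of \eqref{e:ode} has
no poles, $(\al|q)$ vanishes on the hyperplane $\al^\perp$. If $(\al|Y)\ne0$, it follows
that $(\al|q)=0$ identically, and then $\al\in Y$ by the symmetry. The Dynkin diagram is
connected, so $Y$ contains all the simple roots. Then $q$ is constant, a contradiction.
\end{proof}

\subsection{Highest weight modules}

Let $y$ lie in the closure of a chamber $C$. There are $u^r$ classes
$\zeta\in\fh_\RR/Q^*$ with $u\zeta\equiv y$. For each of them put
\begin{equation}\label{e:mu}
\mu_\zeta=\tr(\zeta)-\tr(y).
\end{equation}
If $y$ is on the boundary of $C$, take the limit as $y$ is approached from $C$ and $\zeta$
moves with it. By Lemma~\ref{l:rho}(a),
\begin{equation}\label{e:mumod}
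\mu_\zeta\equiv y-\zeta\pmod Q .
\end{equation}
So by \eqref{e:coprime} the weights $\mu_\zeta$ are distinct modulo $Q$.

\begin{proposition}\label{p:zeros}
The components of $P_C$ generate a radical ideal. Its zeros are the $u^r$ points
$\tr(\zeta)+y/u$. They correspond to the highest weights $\mu_\zeta$ of $\fg^y$.
\end{proposition}

\begin{proof}
We may take $y$ generic. Write $C(y)$ for the chamber of $y$. We claim that $P_{C(y)}$
vanishes at $\Lambda=\rho_{C(y/u)}$. For small $y\in C_0$ this says that
$\Phi(a)_0|0\rangle=0$, which is true.

Let $y$ cross the wall of $\al+n\delta$. If $u\nmid n$, then $y/u$ crosses no wall, and
$\ell\in n/u+\frac1D\ZZ$ is not zero. The claim is preserved by \eqref{e:wall}. If
$u\mid n$, then $y/u$ crosses the wall of $\al+(n/u)\delta$. By Lemma~\ref{l:rho},
$\ell=0$ and $\Lambda$ changes to $\Lambda-\eta\al$. The claim is preserved by
\eqref{e:wall0}. So it holds for all $y$.

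Apply the claim to $y+\omega$, $\omega\in Q^*$, and use \eqref{e:flow}. We find that
$P_{C(y)}$ vanishes at $\tr(\zeta)+y/u$ for $\zeta=(y+\omega)/u$. These are $u^r$ distinct
zeros. By Proposition~\ref{p:lead} the $r$ components of $P_C$ have degree $u$ and have no
common zeros at infinity. By B\'ezout's theorem the quotient of $\CC[\fh]$ by them has
dimension $u^r$.
\end{proof}

Let $\fu\subset\fg^y$ be spanned by the root vectors which are positive for $C$. Let
$E_\zeta$ be the irreducible $\fg^y$-module with highest weight $\mu_\zeta$.

\begin{corollary}\label{c:O}
Each $E_\zeta$ is an $A_y$-module. Every $A_y$-module on which $\fu$ acts locally
nilpotently is a direct sum of modules $E_\zeta$.
\end{corollary}

\begin{proof}
The submodule $\varphi(\fg^y)E_\zeta$ misses the highest weight, so it is zero. Let $M$ be
as in the statement. By Proposition~\ref{p:zeros}, $M^\fu$ is spanned by weight vectors
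with weights $\mu_\zeta$. Each of them generates an irreducible module, because the
$\mu_\zeta$ are distinct modulo $Q$. Let $M'$ be the sum of these modules.

If $M'\ne M$, then $M/M'$ has a singular vector of some weight $\mu_\zeta$. Lift it to a
generalized weight vector $v$. No weight $\mu_\zeta+\al$, with $\al$ a root of $\fu$,
occurs in $M'$. Hence $v\in M^\fu\subset M'$, a contradiction.
\end{proof}

\begin{theorem}\label{t:affine}
At a boundary admissible level, $L_k(\fg)=V^k/I$. Its associated variety $\cN_u$ consists
of nilpotent elements of $[\fg_{\bar0},\fg_{\bar0}]$. It has exactly $u^r$ irreducible
highest weight modules, with the highest weights
\[
-\sum_{\al\in\Delta_+}s_\al\{\al(\zeta)\}\,\al,\qquad\zeta\in\tfrac1uQ^*/Q^* .
\]
Every $L_k(\fg)$-module in the category $\mathcal O$ is a direct sum of these.
\end{theorem}

\begin{proof}
Take $y=0$ and $C=C_0$; the listed weights are the $\mu_\zeta$. The proof of
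Corollary~\ref{c:O} applies to $V^k/I$-modules once the Sugawara operator $L_0^\fg$ is
adjoined to $\fh$, since its eigenvalue on a singular vector is determined by the
$\fh$-weight. In particular the highest weight module $V^k/I$ is irreducible. The set
$\cN_u$ is closed and $G$-stable, so it contains the semisimple parts of its elements.
These are zero by Proposition~\ref{p:lead}.
\end{proof}

\section{Quantum reduction}\label{s:red}

\subsection{The complex}

Let $e,x,f$ be an $sl(2)$ triple in $\fg_{\bar0}$ with $[x,f]=-f$, and let
$\fg=\bigoplus_j\fg_j$ be the gradation by $\ad x$. Let $\sigma\in G$ be an element of
finite order which fixes the triple. The centralizer of $x$ in $G$ is connected. So we can
choose $\fh$ with $x\in\fh$ and $\sigma=e^{2\pi i\ad\epsilon}$, where $\epsilon\in\fh_\RR$
is rational.

Let $F$ be the vertex algebra of the ghosts $b^\al,c_\al$, $\al(x)>0$, and of the neutral
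superfermions $\psi_\al$, $\al(x)=\half$. The algebra $W^k=W^k(\fg,f)$ is the cohomology of
$\cC=V^k\otimes F$ with respect to the zero mode $d$ of the field
\[
\sum_\al\big(s_\al e_\al+(f|e_\al)\big)b^\al+\sum_\al b^\al\psi_\al
+(\text{the cubic ghost term}).
\]
We give $b^\al$ the ghost number $1$. Its conformal dimension is $\al(x)$, and a current
$a\in\fg_j$ has dimension $1-j$. Let $J^{(a)}$ be the current $a$ corrected by the ghost
bilinear term, as in Section~4.3 of \cite{N}. We use the following facts from Theorem~4.1
of \cite{KW1} and its proof.

\begin{enumerate}
\item[(K1)] The fields $c_\al$ and $dc_\al$ close linearly under the operator product
expansion. One has $dc_\al=J^{(e_\al)}+(f|e_\al)\pm\psi_\al$, where the last term is
present only for $\al(x)=\half$.
\item[(K2)] The \emph{basic fields} $J^{(a)}$ ($a\in\fg_{\le0}$), $\psi_\al$, $b^\al$ have
positive dimensions and close linearly, up to central terms. They freely generate a
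$d$-stable subalgebra $\cC^-$.
\item[(K3)] Call the \emph{linear part} of a field of $\cC^-$ its terms of degree one
without derivatives. The linear part of $d$ kills the $b^\al$. On the other basic fields it
is, up to signs, the map $\fg_{\le1/2}\to\fg_{>0}^*$, $a\mapsto(f|[a,\cdot\,])$. This map
is onto and has kernel $\fg^f$.
\item[(K4)] $W^k$ is freely generated by cocycles $w_i\in\cC^-$ of ghost number zero with
linear parts $J^{(a_i)}$, where $\{a_i\}$ is a homogeneous basis of $\fg^f$.
\end{enumerate}

We take the $w_i$ to be eigenvectors of $\sigma$. In a twisted module a field $v$ of
dimension $\Delta$ is expanded as $\sum v_nz^{-n-\Delta}$. The twisted normal ordering
formula (Appendix~A of \cite{N}) can be written as
\begin{equation}\label{e:NO}
({:}vw{:})_n=\sum_{m<0}v_mw_{n-m}\pm\sum_{m\ge0}w_{n-m}v_m+\sum_{j\ge0}\gamma_j\,(v_{(j)}w)_n ,
\end{equation}
where the constants $\gamma_j$ depend only on the dimension and the twisting of $v$.

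We write $\Zhu(V)$ for the $\sigma$-twisted Zhu algebra of $V$, the algebra by which the
zero modes act on the vectors killed by all positive modes \cite{DK}. Its irreducible
modules are the tops of the irreducible positive energy modules. It is spanned by ordered
monomials in the zero modes of strong generators, and it is finite dimensional if $V$ is
lisse.

\subsection{Twisted modules}

Put
\[
y=x+\epsilon,\qquad \fr=\fg^y,\qquad \fk=\fr_{\bar0},\qquad A=A_y .
\]
The subalgebra $\fr$ contains the triple. The spectral flow by $-\epsilon$ makes a smooth
$\ag$-module into a $\sigma$-twisted $V^k$-module. The mode numbers just introduced are
then the degrees of Section~\ref{s:zm}.

Let $\fn=\fr_{>0}$ and $\chi=-(f|\cdot)$. Choose a maximal isotropic graded subspace
$\fl\subset\fr_{1/2}$ for the form $\chi([\cdot,\cdot])$, and put
$\fm=\fl\oplus\fr_{\ge1}$. The space $\fl^\perp/\fl$ is zero, or odd of dimension one. Let
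$Cl$ be its Clifford algebra.

An $\fr$-module $X$ is a \emph{Whittaker module} if the operators $a-\chi(a)$, $a\in\fm$,
act locally nilpotently. Their common kernel is denoted by $\Wh X$. It is enough to impose
the condition for even $a$, because $U(\fm)$ is finite over $U(\fm_{\bar0})$. Whittaker
modules are stable under tensoring with finite dimensional weight modules. Hence all the
graded components of $\Ind X$ and $\Coind X$ are Whittaker modules if $X$ is.

Let $M=\bigoplus M_n$ be a $\ag$-module graded by depth, with Whittaker components. Put
$N=U(\fn)\otimes_{U(\fm)}\CC_\chi$. The zero modes of the $\psi_\al$ act on $\Hom(N,M_n)$
through $N$, and those of the ghosts act on the Chevalley cochains of $\fn$. Define
\[
\cC(M)=\bigoplus_nC^\bullet\big(\fn,\Hom(N,M_n)\big)\otimes F',
\]
where $F'$ is the Fock space generated by the negative modes of $b,c,\psi$. This is a
$\sigma$-twisted $\cC$-module, exact as a functor of $M$. Its cohomology $H^\bullet(M)$ is
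a positive energy $\sigma$-twisted $W^k$-module.

On the top of $\cC(M)$ the operator $d$ is the Chevalley differential. By Shapiro's lemma
and Lemma~\ref{l:skr}, the cohomology of the top is $\Wh M_0$, in ghost number zero.

\begin{proposition}\label{p:skr}
The functor $\Wh$ is an equivalence from Whittaker $\fr$-modules to modules over
$\Zhu(W^k)\otimes Cl$.
\end{proposition}

\begin{proof}
The algebra $Cl$ acts on $N$ by $\fn$-endomorphisms, so it commutes with the action of
$\cC$. Thus $\Zhu(W^k)\otimes Cl$ acts on the functor $\Wh$. This gives a homomorphism to
the algebra $\cW$ of Lemma~\ref{l:skr}.

The field $w_i$ has a zero mode exactly when $a_i\in\fr$. On cochains of degree zero
$J^{(a)}_0$ acts as $a$ plus a constant. So by (K4) and \eqref{e:NO} the image of $(w_i)_0$
has a symbol with linear part $a_i$. By Lemma~\ref{l:skr}(a) the homomorphism takes a
spanning set of ordered monomials to a basis, so it is an isomorphism. Now apply
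Lemma~\ref{l:skr}(b).
\end{proof}

The next proposition is the super analogue of results of Arakawa \cite{A4}.

\begin{proposition}\label{p:red}
One has $H^i(M)=0$ for $i\ne0$, so $H=H^0$ is exact. For a Whittaker module $X$:

{\rm(a)} the ordered monomials in the negative modes of the $w_i$, applied to a basis of
$\Wh X$, form a basis of $H(\Ind X)$;

{\rm(b)} every nonzero graded submodule of $H(\Coind X)$ meets the top.
\end{proposition}

\begin{proof}
Let $T$ be the top of $\cC(\Ind X)$. Let $U^+$ and $U^-$ be the enveloping algebras of the
negative modes of the fields in (K1) and (K2). The multiplication map
\[
U^+\otimes U^-\otimes T\to\cC(\Ind X)
\]
is bijective, as one sees by filtering by the number of currents. The subspace $U^-T$ is
stable under $\cC^-$ and $d$. The algebra $U^+$ is the enveloping algebra of an acyclic
differential Lie superalgebra, so its cohomology is $\CC$. Hence $H^\bullet(\Ind X)$ is the
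cohomology of $U^-T$.

Filter $U^-T$ by the sum of the dimensions of the basic fields in a monomial. In each depth
this filtration is finite. The associated graded space is $S\otimes T$, where $S$ is the
free supercommutative algebra on the negative modes. A non-negative mode of a basic field
of dimension $\Delta$ raises the filtration by less than $\Delta$: it is either contracted
with another mode or acts on $T$. By \eqref{e:NO}, a field of $\cC^-$ therefore acts on
$S\otimes T$ through its terms without derivatives, with each basic field replaced by its
negative modes.

In particular $d$ induces $\delta\otimes1+1\otimes d$, where $\delta$ is a derivation of
$S$. It is the sum of the linear map (K3), applied mode by mode, and of terms which raise
the polynomial degree. The cohomology of the linear map is the free algebra on the negative
modes of $\fg^f$. Now consider the map
\[
(\text{ordered monomials in the }(w_i)_n,\ n<0)\otimes T\to U^-T .
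\]
It is a map of complexes. By (K4) it is a quasi-isomorphism after passing to the graded
spaces for the above filtration and then for the polynomial degree. So it is a
quasi-isomorphism. This proves (a) and the vanishing for $\Ind X$.

The graded dual of $\cC(\Coind X)$ is a right module over the modes, freely generated from
$T^*$ by the positive modes. The same argument applies to it, with positive and negative
modes interchanged. Its cohomology is generated from $(\Wh X)^*$ by the positive modes of
the $w_i$. This proves (b) and the vanishing for $\Coind X$.

For general $M$, fix a depth and use descending induction on the lowest depth $n_0$ of $M$.
The kernels and cokernels of $\Ind M_{n_0}\to M$ and $M\to\Coind M_{n_0}$ start at a larger
depth. The long exact sequences of the first map give $H^i(M)=0$ for $i>0$. Those of the
second give $H^i(M)=0$ for $i<0$.
\end{proof}

By (a), $H(\Ind X)$ is the universal module generated by the top $\Wh X$. Now let $X$ be
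irreducible with $\dim\Wh X<\infty$. As a $\Zhu(W^k)$-module, $\Wh X$ is an irreducible
module $E$, or the sum of $E$ and its parity change. By exactness $H(L(X))$ is a quotient of
$H(\Ind X)$ and a submodule of $H(\Coind X)$. Hence
\begin{equation}\label{e:irr}
H(L(X))\text{ is a sum of one or two irreducible modules with top }E .
\end{equation}

\subsection{Reduction of the singular vectors}

Let $Z=\{\bar a\mid a\in\fg\}$ be a copy of the adjoint module, and let $V(Z)$ be the
$V^k$-module induced from it. The assignment $\bar a\mapsto\Phi(a)$ extends to a map of
$\cC$-modules $\Phi:V(Z)\otimes F\to\cC$. For $a\in\fg_j$ the vector $\bar a$ has conformal
dimension $u-j$.

The space $\cC^-Z$ is freely generated from $Z$ by the creation modes of the basic fields.
It is a subcomplex, since $d\bar a=\sum\pm b^\al_{(-1)}\overline{[e_\al,a]}$. Its subspaces
of fixed dimension are finite dimensional. Filter it as in the last proof, counting also
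the dimension of $\bar a$. The leading differential is again (K3), and its cohomology lies
in ghost number zero. So the spectral sequences degenerate, and each $\bar a$ lifts to a
cocycle
\begin{equation}\label{e:lift}
v_a=\bar a+\sum(\text{creation modes of basic fields})\cdot\bar a' .
\end{equation}
We choose it with the same dimension and $\sigma$-eigenvalue as $\bar a$. Each $\bar a'$ in
the sum has smaller dimension than $\bar a$. Let $\Psi(a)\in W^k$ be the class of
$\Phi(v_a)$, and put
\[
\bW=W^k/(\Psi(\fg)).
\]

\begin{proposition}\label{p:lisse}
If the orbit $Gf$ is an open subset of $\cN_u$, then $\bW$ is nonzero and lisse.
\end{proposition}

\begin{proof}
Let $\cS=-f+\fg_{\bar0}^e$. Define a homomorphism $\pi:R(\cC)\to\CC[\cS]$ which kills
$b,c,\psi$ and sends a current $a$ to $(a|\cdot)$. It kills $dc_\al$ by (K1). It kills the
differentials of the other generators, because they contain a ghost $b$. So $\pi$ is
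defined on $R(W^k)$. By (K4) it takes the even $w_i$ to a system of coordinates on $\cS$.
Its kernel is thus generated by the odd $w_i$, and is nilpotent.

By \eqref{e:lift} the functions $\pi(\Psi(a))$ are obtained from the components of
$p|_\cS$ by a unitriangular matrix. Their common zero set is $\cS\cap\cN_u$. The orbit of
every point of this set has $f$ in its closure, so it equals $Gf$. Hence the set is the
single point $-f$, and $\bW$ is lisse.

Every element of the ideal $(\Psi(\fg))$ has a representative in $I\otimes F$. So its image
under $\pi$ vanishes at $-f$, and the ideal is proper.
\end{proof}

\begin{proposition}\label{p:ideal}
A Whittaker module $X$ is an $A$-module if and only if the action of $\Zhu(W^k)$ on $\Wh X$
factors through $\Zhu(\bW)$.
\end{proposition}

\begin{proof}
If $X$ is an $A$-module, then $I$ acts by zero on $L(X)$. So $H(L(X))$ is a $\bW$-module
with top $\Wh X$.

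For the converse write $T(X)=C^\bullet(\fn,\Hom(N,X))$. The affine vertex algebra of the
semidirect product $\fg\ltimes Z$, with $Z$ abelian, contains $V(Z)$ as its part linear in
$Z$. The degree zero modes of its generators act on $X\oplus(\fr\otimes X)$: for $a\in\fr$
the mode $\bar a_0$ sends $\xi\in X$ to $a\otimes\xi$ and kills $\fr\otimes X$. Induce this
module and form its complex as above. For $a\in\fr$ the zero mode of the cocycle $v_a$
gives a map of complexes $T(X)\to T(\fr\otimes X)$.

Apply \eqref{e:NO} on the top and use induction on the dimension. From \eqref{e:lift} we get
\[
(v_a)_0\,t=a\otimes t+\sum a'\otimes D_{a'}t,\qquad t\in T(X).
\]
Here the $\bar a'$ have smaller dimension than $\bar a$, and the $D_{a'}$ are polynomials in
the zero modes of the basic fields. So these maps, for $a$ in a basis of $\fr$, identify the
complex $T(\fr\otimes X)$ with a sum of copies of $T(X)$. In particular the spaces
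$(v_a)_0\Wh X$ span $\Wh(\fr\otimes X)$.

The same recursion computes the zero mode of $\Phi(v_a)$, with $\varphi(a')$ in place of
$\bar a'_0$. So $\Psi(a)_0$ is the composition of $(v_a)_0$ with the map induced by the
$\fr$-homomorphism $\varphi:\fr\otimes X\to X$. If all the $\Psi(a)_0$ kill $\Wh X$, this
homomorphism is zero on $\Wh(\fr\otimes X)$. It is then zero by Proposition~\ref{p:skr}.
\end{proof}

\section{The algebra of zero modes}\label{s:zero}

We now carry Corollary~\ref{c:O} over to Whittaker modules. Let $J_\zeta\subset A$ be the
annihilator of $E_\zeta$.

\begin{lemma}\label{l:idem}
Every ideal $B$ of $A$, including zero, is an intersection of some of the $J_\zeta$, and
$B^2=B$.
\end{lemma}

\begin{proof}
The algebra $A'=A/B$ is a Harish-Chandra bimodule over $\fk$. The annihilator of the left
module $A'/A'\fu_{\bar0}$ is an ideal contained in $A'\fu_{\bar0}$, so it is zero by
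Lemma~\ref{l:BG}. On this module $\fu$ acts locally nilpotently. By Corollary~\ref{c:O} it
is a sum of modules $E_\zeta$, which proves the first statement. The ideals $B$ and $B^2$
kill the same irreducible modules, so they are equal.
\end{proof}

We use the following results of Losev (\cite{Lo}, Theorems~1.3.1 and 4.4.1 and
Section~3.5; see also \cite{Gi}). For a Harish-Chandra bimodule $B$ over the semisimple Lie
algebra $\fk'=[\fk,\fk]$, put
\[
B_\dagger=\Big(B\Big/\sum_{a\in\fm_{\bar0}}B\,(a-\chi(a))\Big)^{\ad\fm_{\bar0}} .
\]
This is an exact monoidal functor to bimodules over the finite W-algebra of $(\fk',f)$,
equivariant for the centralizer $\Gamma$ of the triple. \emph{Every $\Gamma$-stable
subbimodule of finite codimension in $B_\dagger$ equals $B'_\dagger$ for a subbimodule
$B'\subset B$.} Also $B_\dagger\ne0$ exactly when $f$ lies in the associated variety of $B$.

The centre of $\fk$ has finitely many eigenvalues on the faithful $A$-module
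$\bigoplus E_\zeta$. So $A$ is a Harish-Chandra bimodule over $\fk'$. By Skryabin's theorem
for $\fk'$, the module $A/\sum A(a-\chi(a))$ is a cyclic projective generator of the
category of Whittaker $A$-modules. This category is therefore equivalent to the category of
$A_\dagger$-modules.

\begin{proposition}\label{p:ss}
If $Gf$ is open in $\cN_u$, then $A_\dagger$ and $\Zhu(\bW)$ are finite dimensional
semisimple algebras. Every $\Gamma$-stable ideal of $A_\dagger$ equals $B_\dagger$ for an
ideal $B\subset A$.
\end{proposition}

\begin{proof}
By Propositions~\ref{p:skr} and \ref{p:ideal}, $A_\dagger$ is Morita equivalent to
$\Zhu(\bW)\otimes Cl$. By Proposition~\ref{p:lisse} both are finite dimensional. Let $K$ be
a $\Gamma$-stable ideal of $A_\dagger$, and let $B\subset A$ be the largest subbimodule with
$B_\dagger=K$. Since $(ABA)_\dagger=A_\dagger KA_\dagger=K$, it is an ideal. By
Lemma~\ref{l:idem}, $K^2=(B^2)_\dagger=K$. Taking for $K$ the radical, which is nilpotent,
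we see that the radical is zero.
\end{proof}

The last ingredient is a linkage principle.

\begin{lemma}\label{l:link}
Let $X$ and $X'$ be irreducible $A$-modules, killed by $J_\zeta$ and $J_{\zeta'}$. Suppose
that $L(X')$ is a subquotient of $\Ind X$, with top at depth $n$. Then $\zeta'$ is conjugate
to $\zeta$ under the Weyl group of $\fk$, and $n=0$.
\end{lemma}

By Lemma~\ref{l:idem}, every irreducible $A$-module is killed by some $J_\zeta$.

\begin{proof}
The module $E_\zeta$ has finite length over $\fk$. So the centre of $U(\fk)$ acts on it, and
hence on $X$, through a finite dimensional quotient. The characters of this quotient are
central characters of highest weights from $\mu_\zeta+Q$. The depth $n$ part of $\Ind X$ is
the tensor product of $X$ with a finite dimensional module whose weights lie in $Q$. By
Kostant's theorem (see \cite{BG}), its generalized central characters also belong to weights
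from $\mu_\zeta+Q$. It has $X'$ as a subquotient. Hence $\mu_{\zeta'}\in w\mu_\zeta+Q$ for
some $w$ in the Weyl group of $\fk$.

We have $wy-y\in Q^*\subset Q$. So \eqref{e:mumod} gives $\zeta'-w\zeta\in Q$, and also
$u(\zeta'-w\zeta)\in Q^*$. By \eqref{e:coprime}, $\zeta'\equiv w\zeta$ modulo $Q^*$.

The operator $L_0^\fg-y_0$ measures the depth up to a constant. It acts on a top by a
central element of $U(\fr)$. By the formula for the twisted Sugawara operator (Section~3.1
of \cite{N}), its value on $E_\zeta$, and therefore on $X$, is
\[
\tfrac u2\big(\mu_\zeta\,\big|\,\mu_\zeta+2\tr(y)\big)+\text{const}
=\tfrac u2\big(\tr(\zeta)\,\big|\,\tr(\zeta)\big)+\text{const}',
\]
where the constants do not depend on $\zeta$. By Lemma~\ref{l:rho}(c) it has the same value
on $X$ and $X'$. So $n=0$.
\end{proof}

\section{Minimal models}\label{s:main}

We first state the two main results and then derive them.

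\subsection{General twisted sector}

\begin{theorem}\label{t:main}
Let $\fg$ be a simple Lie superalgebra with non-degenerate Killing form, and let $k$ be a
boundary admissible level \eqref{e:level}. Let the orbit of $f$ be open in the associated
variety $\cN_u$ of $L_k(\fg)$. Then $W_k(\fg,f)=\bW$, and this vertex algebra is lisse.

For every $\sigma\in G$ of finite order which fixes the $sl(2)$ triple, it has finitely many
irreducible positive energy $\sigma$-twisted modules, and every positive energy
$\sigma$-twisted module is completely reducible.
\end{theorem}

Such an $f$ exists for every $u$, since $\cN_u$ is a finite union of orbits. The
Neveu--Schwarz sector is the case $\sigma=1$. The Ramond sector of \cite{N} is the case
$\sigma=e^{2\pi i\ad x}$. One can also take for $\sigma$ the parity automorphism.

\subsection{Principal W-algebras}

\begin{theorem}\label{t:principal}
Let $f$ be principal in $\fg_{\bar0}$. Let $u$ satisfy \eqref{e:level} and be at least the
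Coxeter number of every simple ideal of $\fg_{\bar0}$. Then Theorem~\ref{t:main} applies to
$f$. The irreducible $\sigma$-twisted $W_k(\fg,f)$-modules are in bijection with the
conjugacy classes of regular semisimple elements $g\in G$ such that
\[
g^u=\sigma\,e^{2\pi i\ad x}.
\]
\end{theorem}

\subsection{Derivation of the rationality}

We prove Theorem~\ref{t:main} for $\bW$, and show at the end that $\bW$ is simple. It is
lisse by Proposition~\ref{p:lisse}, and $\Zhu(\bW)$ is semisimple by
Proposition~\ref{p:ss}. All modules below are positive energy $\sigma$-twisted
$\bW$-modules.

\emph{Step 1: a module $M$ generated by an irreducible top $E$ is irreducible.}
Choose an irreducible Whittaker module $X$ such that $E$ is a summand of $\Wh X$. Then $X$
is an $A$-module by Proposition~\ref{p:ideal}, and $M$ is a quotient of $H(\Ind X)$. Suppose
that $M$ is reducible. The lowest component of a proper nonzero submodule contains an
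irreducible $\Zhu(\bW)$-module $E'$, at some depth $n>0$.

Each component of $\Ind X$ is a tensor product of $X$ with a finite dimensional module. So
it has a finite dimensional space of Whittaker vectors, and finite length over $\fr$. Hence
$\Ind X$ has a finite filtration whose factors are irreducible or start at a depth greater
than $n$. By exactness and \eqref{e:irr}, $E'$ is a summand of $\Wh X'$ for one of the
irreducible factors $L(X')$, with top at depth $n$. By Proposition~\ref{p:ideal}, $X'$ is an
$A$-module. This contradicts Lemma~\ref{l:link}.

\emph{Step 2: an extension $0\to M'\to M\to M''\to0$ of irreducible modules splits.}
Let $h'$ and $h''$ be the lowest eigenvalues of $L_0$ on $M'$ and $M''$. Suppose first that
$h''-h'$ is not a positive real number. Then the generalized eigenspace of $L_0$ in $M$ with
eigenvalue $h''$ is killed by all positive modes. It is a semisimple $\Zhu(\bW)$-module, so
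the top of $M''$ lifts to it. By Step~1 the lift generates a copy of $M''$. If $h''-h'>0$,
apply the same argument to the contragredient extension, which is $\sigma^{-1}$-twisted.

\emph{Step 3: every module $M$ is completely reducible.}
Let $M'$ be the sum of the irreducible graded submodules. If $M'\ne M$, then $M/M'$ contains
an irreducible submodule $M''$ by Step~1. Lift a nonzero top vector of $M''$ to a
homogeneous vector $v$. The module generated by $v$ is spanned by ordered products of
negative, zero and positive modes of the $w_i$ applied to $v$. The finitely many zero modes
act locally finitely on $M'$ and on $M''$, hence on this module. So its generalized
$L_0$-eigenspaces are finite dimensional. There are finitely many irreducible modules, so it
has finite length. By Step~2 it lies in $M'$, a contradiction.

Finally take $\sigma=1$. The module $\bW$ is generated by its one dimensional top, so it is
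irreducible by Step~1. Hence $\bW=W_k(\fg,f)$. \qed

\subsection{Derivation of the list of modules}

We prove Theorem~\ref{t:principal}. By equivariance $p(f)$ is an even element of
$\fg_{-u}$. There are no nonzero such elements, by the assumption on $u$. So $f\in\cN_u$,
and its orbit is open by Theorem~\ref{t:affine}. The element $\sigma e^{2\pi i\ad x}$ is
central in $G$, so $\fk=\fg_{\bar0}$. The conjugacy classes in the theorem are the Weyl
group orbits of those $\zeta$ for which $\al(\zeta)\notin\ZZ$ for all even roots $\al$. By
Propositions~\ref{p:skr} and \ref{p:ideal} we have to count the irreducible Whittaker
$A$-modules.

First, $J_\zeta$ does not depend on the chamber $C$ adjacent to $y$. Cross a wall through
$y$, and let $\ell$ be as in the proof of Proposition~\ref{p:zeros}. If $\ell=0$, or if
$\al$ is isotropic, the module $E_\zeta$ does not change. Otherwise $\ell\notin\frac1D\ZZ$.
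The two Verma modules over the rank one subalgebra, with highest weight $\mu$ and with
lowest weight $\mu+\al$, are then irreducible. Each is a subquotient of the localization of
the other at a root vector, so they have the same annihilator. This annihilator determines
$J_\zeta$: an ideal kills $E_\zeta$ exactly when its Harish-Chandra projection to the rank
one subalgebra kills the Verma module.

Inner automorphisms preserve ideals, so $J_{w\zeta}=J_\zeta$ for $w$ in the Weyl group.
Conversely, if $J_\zeta\subset J_{\zeta'}$, then $\zeta$ and $\zeta'$ are conjugate, by
Lemma~\ref{l:link} with $X=X'=E_{\zeta'}$. By Lemma~\ref{l:idem}, $A$ is the product of the
simple algebras $A/J_\zeta$, one for each orbit.

If $\zeta$ is regular, then by \eqref{e:mumod} no even root is integral for the weights of
$E_\zeta$. All its composition factors over $\fk$ are Verma modules, so
$(A/J_\zeta)_\dagger\ne0$. If $\al(\zeta)\in\ZZ$ for an even root $\al$, choose $C$ with a
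wall through $y$ parallel to $\al^\perp$. Then $\ell=0$ on this wall, and $e_{\pm\al}$ act
locally nilpotently on $E_\zeta$. No composition factor over $\fk$ is a Verma module. So the
associated variety of $A/J_\zeta$ is smaller than the nilpotent cone, and
$(A/J_\zeta)_\dagger=0$.

It remains to see that a nonzero $(A/J_\zeta)_\dagger$ is simple. For principal $f$ the
group $\Gamma$ is central. It acts by scalars on the irreducible components of
$\fg_{\bar1}$. So each of its elements acts on $\fg$ trivially, as the parity automorphism,
or as the exponential of a central element of $\fk$. All of these preserve every ideal of
$A_\dagger$. By Proposition~\ref{p:ss}, every ideal of $(A/J_\zeta)_\dagger$ comes from an
ideal of $A/J_\zeta$. \qed

\section{Examples}\label{s:ex}

The table lists the principal minimal models. The last column is the number of irreducible
modules given by Theorem~\ref{t:principal}. It is the same in all the sectors, because every
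central element of $G$ has a central $u$-th root. We write $v=(u-1)/2$, and we regard
$osp(2|2)$ as $sl(2|1)$.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c}
\fg&u\text{ is prime to}&\text{range}&\text{number of modules}\\ \hline
sl(m|n)&m-n&u\ge m,n&\frac1u\binom um\binom un\\
osp(2m+1|2n)&2(2m-2n-1)&v\ge m,n&\binom vm\binom vn\\
osp(2m|2n)&2(m-n-1)&v\ge m-1,n&\big(2\binom vm+\binom v{m-1}\big)\binom vn\\
G(3)&6&u\ge7&\frac1{24}(u-1)^2(u-5)\\
F(4)&6&u\ge7&\frac1{96}(u-1)^2(u-3)(u-5)
\end{array}
\]
At these levels the central charge formula of \cite{KRW} becomes
\begin{equation}
c=\sdim\fg_0-\half\sdim\fg_{1/2}-u\sdim\fg+12\sum_{j>0}j\Big(1-\frac ju\Big)\sdim\fg_j .
\end{equation}

\subsection{$sl(m|n)$ and $osp(m|2n)$}

For these superalgebras $\cN_u$ can be found for every $u$. Assume that $\fg$ has isotropic
roots. Put $h=m-n$ for $sl(m|n)$ and $h=m-2n-2$ for $osp(m|2n)$. We claim that, up to a
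scalar, in the defining representation
\begin{equation}\label{e:ber}
p(a)=\text{the coefficient of }t^u\text{ in }\ \Ber(1-ta)^{u/h}\,(1-ta)^{-1}.
\end{equation}

The polynomial solutions of \eqref{e:ode} form a space of dimension one. Indeed, at a
nonzero point of a line cut out by roots, the value of a nonzero solution is nonzero and
lies on this line. So it is enough to check that \eqref{e:ber} is a nonzero solution.

Let $a_i$ and $p_i$ be the diagonal entries, with parity signs $s_i$. Put
$g_{ij}=(p_i-p_j)/(a_i-a_j)$. For $j\ne i$ the equations \eqref{e:ode} read
\[
\frac{\partial p_i}{\partial a_j}=-\frac uh\,s_j\,g_{ij}\quad\text{for }sl,\qquad
\frac{\partial p_i}{\partial a_j}=-\frac uh\,s_j\,(g_{ij}-g_{i,-j})\quad\text{for }osp .
\]
They follow by differentiating \eqref{e:ber}. The equations with $j=i$ then follow from
Euler's identity and from $\sum s_ip_i=0$, which holds for the exponent $u/h$. The solution
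is nonzero at an isotropic root, where the Berezinian equals $1$.

For nilpotent $a$, \eqref{e:ber} gives $p(a)=a^u$. Hence
\begin{equation}
\cN_u=\{a\in\fg_{\bar0}\mid a^u=0\}.
\end{equation}
For example, $W_k(sl(m|n),f)$ is lisse and rational for every $u\ge2$ prime to $m-n$, when
$f$ has the Jordan type $(u,\dots,u,m'\,|\,u,\dots,u,n')$ with $0\le m',n'<u$.

\subsection{$osp(1|2)$, $sl(2|1)$ and $osp(3|2)$}

For $osp(1|2)$ one gets the $N=1$ minimal models of type $(3,u)$, with $(u-1)/2$ modules in
each sector. For $sl(2|1)$ one gets the $N=2$ minimal models, with $c=3-6/u$ and $u(u-1)/2$
modules. The principal W-algebra of $osp(3|2)$ is the algebra $SW(3/2,2)$. It is lisse and
rational at $c=-3+9/u$ for every odd $u\ge3$, with $(u-1)^2/4$ modules in each sector.

\subsection{$G(3)$ and $F(4)$}

The central charges of the principal series are
\[
G(3):\ c=58-3u-\frac{327}u,\qquad\qquad F(4):\ c=\frac{251}2-8u-\frac{492}u .
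\]
For $u=7$ both algebras have three modules in each sector, with $c=-68/7$ and $c=-11/14$.
These are the data of the Virasoro model $(2,7)$ and of the $N=1$ model $(3,7)$. For $u=11$
there are $25$ and $50$ modules.

\section{Discussion}\label{s:disc}

When $\fg$ is a Lie algebra, Theorem~\ref{t:affine} and the rationality of the W-algebras
are known for all admissible levels \cite{A1,A2,A3,AE,McR}. The highest weights are found in
\cite{A3} by reduction to $sl(2)$. Here this step is replaced by Propositions~\ref{p:lead}
and \ref{p:zeros}, in which isotropic roots cause no difficulty. Extensions between modules
are excluded by Lemma~\ref{l:link}, so the theory of tensor categories is not needed.

Several ingredients have known counterparts. The operators in \eqref{e:wall} are those of the
dynamical Weyl group \cite{EV} on the zero weight space of the adjoint module. For ordinary
root systems, \eqref{e:ode} is the equation for singular polynomials of Dunkl operators in
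the reflection representation \cite{FS}. Formula \eqref{e:ber} extends Dunkl's formula
\cite{Du}. The number $u^r$ is the dimension of the corresponding module over the Cherednik
algebra \cite{BEG}; its relation to boundary admissible weights is discussed in \cite{SXY}.

We do not claim that our list contains all the minimal models. The other $N=1$ models show
that it does not. The superalgebras $psl(n|n)$, $osp(2n+2|2n)$ and $D(2,1;a)$ are not
covered, since for them $h^\vee=0$ and the boundary level is critical. As in \cite{N}, only
twistings which fix a Cartan subalgebra have been considered.

\appendix

\section{Whittaker modules and Harish-Chandra bimodules}

The first lemma is Skryabin's theorem for the superalgebra $\fr$. We follow the proof of Gan
and Ginzburg \cite{GG}. Let $\cQ=U(\fr)\otimes_{U(\fm)}\CC_\chi$ and $\cW=\Wh\cQ$. Then
$\cW$ is the algebra of endomorphisms of the functor $\Wh=\Hom_\fr(\cQ,\cdot)$. Filter $\cQ$
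by giving $\fr_j$ the degree $1-j$. Then $\gr\cQ=S(\fr/\fm)$ has generators of positive
degree.

\begin{lemma}\label{l:skr}
{\rm(a)} Take elements of $\cW$ such that the linear parts of their symbols form a basis of
$\fr^f\oplus\fl^\perp/\fl$. Then the ordered monomials in them form a basis of $\cW$.

{\rm(b)} The functor $\Wh$ is an equivalence from Whittaker modules to $\cW$-modules. For a
Whittaker module $X$ one has $H^i(\fm,X\otimes\CC_{-\chi})=0$ for $i>0$.
\end{lemma}

\begin{proof}
Give $\fm_j^*$ the degree $j$. The Chevalley complex of $\fm$ with coefficients in $\gr\cQ$
is a free supercommutative algebra with finite dimensional homogeneous components. Its
differential is the sum of the linear map $\fr/\fm\to\fm^*$, $a\mapsto\chi([\,\cdot,a])$,
and of terms which raise the polynomial degree. The linear map is onto and has kernel
$\fr^f\oplus\fl^\perp/\fl$. So the cohomology lies in degree zero and is freely generated by
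lifts of this kernel. It follows that it equals $\gr\cW$. This gives (a), and shows that
$\gr\cQ$ is free over $\gr\cW$.

For a $\cW$-module $E$, filter $\cQ\otimes_\cW E$ by the first factor. The graded space is
the tensor product of $E$ with the quotient of $\gr\cQ$ by the generators of $\gr\cW$. Now
the linear part of the differential is bijective. So the cohomology of $\cQ\otimes_\cW E$ is
$E$, in degree zero.

For a Whittaker module $X$, the map $\cQ\otimes_\cW\Wh X\to X$ is therefore bijective on
Whittaker vectors. Its kernel has no Whittaker vectors, so it is zero. By the vanishing of
$H^1$ the same holds for the cokernel.
\end{proof}

The second lemma is a form of the theorem of Bernstein and Gelfand \cite{BG}. Let $\fk$ be a
reductive Lie algebra with a Borel subalgebra $\fh\oplus\fu_{\bar0}$. Put $U=U(\fk)$, and let
$\mathcal Z$ be the centre of $U$. A \emph{Harish-Chandra bimodule} is a finitely generated
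$U$-bimodule on which the adjoint action is locally finite and semisimple.

\begin{lemma}\label{l:BG}
In a Harish-Chandra bimodule $B$, an $\ad\fk$-stable subspace of $B\fu_{\bar0}$ is zero.
\end{lemma}

\begin{proof}
After tensoring $B$ with a finite dimensional module, it is enough to show that a nonzero
$b\in B^\fk$ does not lie in $B\fu_{\bar0}$. The $\mathcal Z$-module $B^\fk$ is finitely
generated. So there is a power $\mathfrak a$ of a maximal ideal with
$b\notin B^\fk\mathfrak a=(B\mathfrak a)^\fk$, and we may assume that $B\mathfrak a=0$.

Let $\lambda$ be a dominant weight with this central character. Let $R$ be the local factor
of $S(\fh)/\mathfrak aS(\fh)$ at $\lambda$. It is free over $\mathcal Z/\mathfrak a$. The
Verma module $M=U\otimes_{U(\fh\oplus\fu_{\bar0})}R$ is projective in the category
$\mathcal O$ over $R$. So both sides of the natural map
\[
B^\fk\otimes_{\mathcal Z}R\to\Hom_{U\otimes R}(M,B\otimes_UM)
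\]
are right exact in $B$.

For $B=E\otimes U/\mathfrak aU$, with $E$ finite dimensional, both sides are free
$R$-modules of finite rank. Modulo the maximal ideal of $R$ the map is bijective, because
$U/\text{Ann}\,M(\lambda)$ is the algebra of all $\ad$-finite endomorphisms of $M(\lambda)$
\cite{BG}. So it is bijective for these $B$, and then for all $B$. Thus the homomorphism
$\xi\mapsto b\otimes\xi$ is nonzero. If $b$ lay in $B\fu_{\bar0}$, it would kill the
generator of $M$.
\end{proof}

\end{document}
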